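\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Pointed curves over subvarieties of $\mathrm{M}_g$]{The Kodaira dimension of the moduli of pointed curves over subvarieties of $\mathrm{M}_g$}
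\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moduli space $Z_n$ of $n$-pointed curves whose underlying curve lies in an arbitrary subvariety $Z$ of the moduli space of curves of genus $g\geq2$. We show that $Z_n$ is of general type for all $n\geq 4g+6$, with a single exception in each genus: the hyperelliptic locus with $n=4g+6$. It follows that the optimal exponent in the correlation theorem of Caporaso, Harris and Mazur is $4g+7$. The main ingredient is a lower bound for the log canonical degree of $Z$ along a curve. We obtain it from Bogomolov's inequality for a parabolic modification of the cotangent bundle of the universal curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Each marked point adds a copy of the relative dualising sheaf to the canonical class of a moduli space of curves of genus $g\geq 2$, and so pushes the space towards general type. Let $Z\subset \rM_g$ be an irreducible closed subvariety, and let
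\[
Z_n=\left\{[C,p_1,\ldots,p_n]\in\rM_{g,n}\;\middle|\;[C]\in Z\right\}.
\]
The correlation theorem of Caporaso, Harris and Mazur \cite{CHM}, see also \cite{Ab}, says that $Z_n$ is of general type when $n$ is large. It is the geometric input in their proof that Lang's conjecture implies uniform bounds for rational points on curves. The argument gives no value of $n$, and the value it requires depends on $Z$.

Explicit values are known for particular loci. The case $Z=\rM_g$ has been studied since the work of Harris--Mumford \cite{HM} and Logan \cite{Lo}, and genus three was completed recently by de Preter \cite{dP}. For the hyperelliptic locus $\rH_g$, Benzo \cite{Be} and Agostini--Barros \cite{AB} showed that $\rH_{g,n}$ is uniruled when $n\leq 4g+5$. Following a calculation of Schwarz \cite{Sc}, Barros and Mullane \cite{BM} proved that it has Kodaira dimension $4g+3$ when $n=4g+6$, and is of general type from then on. The general type results rest on a formula for the canonical class, a supply of effective divisors, and an analysis of singularities. For an arbitrary $Z$ we know neither the canonical class nor the singularities.

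In this paper we show that the hyperelliptic threshold holds for every subvariety of $\rM_g$, and that it characterises the hyperelliptic locus. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g\geq2$, let $Z\subset\rM_g$ be an irreducible closed subvariety, and let $n\geq 4g+6$. Then $Z_n$ is of general type, unless $Z=\rH_g$ and $n=4g+6$.
\end{theorem}

Together with \cite{BM} this determines the Kodaira dimension of every $Z_n$ with $n\geq4g+6$. In particular none of these spaces is uniruled. It also gives the optimal form of the correlation theorem. For a family $X\to T$ we write $X^n_T$ for the $n$-th fibre power.

\begin{corollary}\label{cor:CHM}
Let $X\to T$ be a family of smooth projective curves of genus $g\geq2$ over a variety, whose image in $\rM_g$ has dimension $d$. For $n\geq 4g+7$ the variety $X^n_T$ dominates a variety of general type of dimension $d+n$, and is itself of general type if $d=\dim T$. On the other hand, in every genus there is a family such that $X_T^{4g+6}$ dominates no variety of general type of positive dimension.
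\end{corollary}

We work on a resolution $Y$ of a compactification of $Z_n$ and bound the degree of $K_Y$ on moving curves. Let $\lambda$ be the degree of the Hodge bundle on such a curve. Roughly speaking, each marking contributes at least $\lambda/g$. Each singular fibre contributes $-1$, and by the slope inequality there are at most $(8+4/g)\lambda$ of these. This is enough for $n\geq 8g+5$. To reach the correct bound one has to show that the log canonical class of $Z$ makes up for about half of the singular fibres, whatever $Z$ is. This is our second result.

Let $f:S\to B$ be a family of stable curves of genus $g$ over a smooth projective curve, with smooth general fibre. We call a fibre \emph{simple} if it is irreducible with exactly one node, and $S$ is smooth at that node.

\begin{theorem}\label{thm:degree}
Assume that $f$ is not isotrivial. Let $s$ be the number of simple fibres and $\kappa=\omega_f^2$. Let $Q$ be a quotient bundle of $f_*\omega_f^{\otimes2}$ of rank $d$, through which the logarithmic Kodaira--Spencer map $f_*\omega_f^{\otimes 2}\to\Omega_B(\log)$ factors. Then
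\[
\deg Q\;\geq\;\min\left\{\frac s2,\ \Big(\frac14-\xi\Big)s+\frac\kappa2\right\}-\frac{\kappa}{4g-4},
\]
where $\xi=0$ if $d\leq 2g-3$, and $\xi=\frac{9}{64g^2}$ otherwise.
\end{theorem}

In the application, $Q$ is the log cotangent bundle of $Z$ along $B$. For a general pencil of curves of bidegree $(2,g+1)$ and $Z=\rH_g$ one has $s=8g+4$, $\kappa=4g-4$ and $\deg Q=4g-2$, so the bound is attained up to the term $\xi s<1$.

The quotient $Q$ defines an extension of $\omega_f$ by $f^*Q$. We give this extension parabolic weights along the simple fibres and apply Bogomolov's inequality in the relative form used by Moriwaki \cite{Mo}. When it is unstable on the general fibre we sum over the Harder--Narasimhan filtration, in the manner of Miyaoka \cite{Mi} and Langer \cite{La}. The key point is that, by Clifford's theorem, the factors of slope less than two come from deformations supported on a curve in $S$. Adjunction then bounds the number of nodes lying on that curve.

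\subsection*{Outline}
In Section \ref{sec:test} we reduce Theorem \ref{thm:main} to an inequality on curves and count the degenerate fibres. In Section \ref{sec:canonical} we estimate the canonical class. Section \ref{sec:hyp} contains two further estimates for proper subvarieties of $\rH_g$, which are needed only for $n=4g+6$. In Section \ref{sec:kod} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:CHM} from Theorem \ref{thm:degree}, which is proved in Section \ref{sec:bog}.

\subsection*{Conventions}
The ground field is $\mathbb{C}$. Calligraphic letters $\Mbar_{g,n}$ denote moduli stacks and roman letters their coarse spaces. We write $x_+=\max\{x,0\}$.

For $f:S\to B$ as above we put $\omega=\omega_f$, $E=f_*\omega$, $W=f_*\omega^{\otimes2}$, $\lambda=\deg E$ and $\kappa=\omega^2$. The bundle $W$ is the pullback of the log cotangent bundle of $\Mbar_g$. A node with local equation $xy=t^k$ has \emph{thickness} $k$. The total thickness of the non-separating nodes is $\delta_0$, and that of the separating nodes is $\delta_+$. We use freely that $\omega$ is nef, that $\kappa>0$ unless $f$ is isotrivial, and that
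\[
12\lambda=\kappa+\delta_0+\delta_+,\qquad \deg W=\lambda+\kappa,
\]
see \cite{ACG}. Moriwaki's inequality \cite{Mo} gives
\begin{equation}\label{eq:moriwaki}
\delta_0+\frac{4g-4}{g}\,\delta_+\leq A\lambda,\qquad\text{where}\quad A=8+\frac4g .
\end{equation}
In particular
\begin{equation}\label{eq:slope}
\kappa\geq\frac{g-1}{2g+1}(\delta_0+\delta_+).
\end{equation}

\section{Stable reduction and test curves}\label{sec:test}

In Sections \ref{sec:test}--\ref{sec:kod} we fix $Z$ of dimension $d$ and $n\geq4g+6$. Since $n>2g+2$, smooth $n$-pointed curves have no automorphisms and $Z_n$ carries a universal family. Let $Y$ be a projective resolution of the closure of $Z_n$ in $\overline{\rM}_{g,n}$, and let $Y^\circ\subset Y$ be a dense open subset which embeds in $Z_n$.

Let $t$ be a local equation for a prime divisor of $Y$. There is a smallest $m\geq1$ such that, near the general point of the divisor, the unpointed family extends to a stable family over the cover $Y'$ defined by $t=\tau^m$. The markings extend to sections, which may meet each other and the nodes. The group $\mu_m$ acts on the extended family. As $m$ is minimal, it acts faithfully on the general fibre over $\tau=0$.

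Let $D$ be the sum of the prime divisors for which either $m>1$ or this fibre is singular. Choose an open set $Y^1\subset Y$, with complement of codimension at least two, on which $D$ is smooth and the above description holds at every point. Finitely many times below we will shrink $Y^\circ$, or remove a subset of codimension two from $Y^1$.

A \emph{test curve} is a smooth irreducible projective curve $B\subset Y^1$ which meets $Y^\circ$, is transverse to $D$, and is not contracted in $\rM_g$ if $d>0$.

\begin{lemma}\label{lem:criterion}
Let $H$ be a nef and big $\mathbb{Q}$-divisor on $Y$ and let $\eta>0$. If $K_Y\cdot B\geq \eta H\cdot B$ for every test curve $B$, then $K_Y$ is big.
\end{lemma}

\begin{proof}
Let $p=\dim Y$ and let $H'$ be ample. Suppose that $x>0$ is rational and $K_Y+xH'$ is big. By \cite[Thm. 1.2]{BCHM} there is a birational map $Y\dashrightarrow Y_x$ to a normal projective variety, whose inverse contracts no divisor, such that the pushforward $L$ of $K_Y+xH'$ is ample and $L^p=\vol(K_Y+xH')$. Away from a subset of codimension two, $Y_x$ is isomorphic to an open subset of $Y^1$. So for $k$ large and divisible, a general complete intersection $B$ of $p-1$ members of $|kL|$ is a test curve. The Khovanskii--Teissier inequality on a common resolution gives
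\[
k^{p-1}L^p\geq K_Y\cdot B\geq\eta H\cdot B\geq \eta k^{p-1}(H^p)^{1/p}(L^p)^{(p-1)/p}.
\]
Hence $\vol(K_Y+xH')\geq\eta^pH^p$. By continuity of the volume, $K_Y+x_0H'$ is big for the infimum $x_0$ of all such $x$. Bigness is an open condition, so $x_0=0$.
\end{proof}

We apply this to
\[
H=\lambda+\psi_1+\ldots+\psi_n,
\]
where $\psi_i$ is pulled back from $\overline{\rM}_{g,1}$ by the map which keeps only the $i$-th marking. All the summands are nef, and $\lambda$ is big on the closure of $Z$ by the Torelli theorem. Thus $\lambda^d\psi_1\cdots\psi_n>0$, and $H$ is nef and big.

\subsection{Degenerate fibres}
Let $B$ be a test curve. Choose a finite cover $B'\to B$ whose ramification index over each point of $B\cap D$ is the corresponding integer $m$. We obtain a stable family $f:S\to B'$. In Sections \ref{sec:test}--\ref{sec:kod}, \emph{all degrees and total thicknesses on $B'$ are divided by $\deg(B'/B)$}. This defines $\lambda,\kappa,\delta_0,\delta_+$, and these numbers do not change when $B'$ is enlarged.

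Let $\Sigma\subset B\cap D$ be the set of points where $m=1$ and the fibre is simple. Put $s=|\Sigma|$ and $r=D\cdot B-s$.

Recall that the \emph{age} of a linear map with eigenvalues $e^{2\pi i x_j}$, $0\leq x_j<1$, is $\sum x_j$. For $b\in B\cap D$ let $\gamma$ be the generator of $\mu_m$ with $\gamma^*\tau=e^{2\pi i/m}\tau$, and let $\alpha_b$ be the age of $\gamma^*$ on $H^0(C_b,\omega)$, where $C_b$ is the stable fibre. We set
\[
\alpha=\sum_b\alpha_b,\qquad \chi=\lambda+\alpha,\qquad \delta^*=\delta_0-s+\frac{4g-4}{g}\,\delta_+ .
\]
As in the Reid--Tai analyses of \cite{HM,BM}, elliptic tails with an automorphism of order six need separate attention.

\begin{lemma}\label{lem:age}
Let $\gamma$ be a non-trivial automorphism of a stable curve $C$ of genus $g\geq2$, of age less than $1/4$ on $H^0(C,\omega)$. Then $\gamma$ has order $6$ and age $1/6$, and $C$ has a separating node.
\end{lemma}

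\begin{proof}
The action on $H^0(C,\omega)$ is faithful by \cite[Thm. 1.13]{DM}. Taking residues exhibits this space as an extension of the first homology of the dual graph by the holomorphic forms on the normalisation. So the eigenvalues together with their complex conjugates form a Galois stable set.

For every $q\geq2$ other than $6$ there is an integer $k$ prime to $q$ with $q/4\leq k\leq q/2$. Indeed, take $k=1$ for $q=2$, and otherwise take $(q-1)/2$, $q/2-1$ or $q/2-2$ according as $q$ is odd, divisible by $4$, or neither. An eigenvalue of such an order $q$ would force the age to be at least $1/4$. Therefore the eigenvalues are $e^{2\pi i/6},1,\ldots,1$. This gives the order and the age.

The homology of the dual graph is a real representation, so $\gamma$ acts trivially on it. The non-trivial eigenvalue therefore occurs on an orbit of components of the normalisation. The trace on the forms of this orbit is non-zero, so the orbit is a single component $X$, of some genus $h\geq 1$. By the Lefschetz formula $\gamma$ has $3-2h$ fixed points on $X$. Hence $h=1$ and there is exactly one fixed point.

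Since $g\geq2$, some node has a branch on $X$. If this node were non-separating, it would lie on a simple cycle of the dual graph. The corresponding residues on $X$ are $+1$ at one point, $-1$ at another, and zero elsewhere. They are preserved by $\gamma$, which gives two fixed points, a contradiction.
\end{proof}

\begin{proposition}\label{prop:count}
For every test curve,
\[
2r\leq\delta^*+A\alpha\qquad\text{and}\qquad s+\delta^*\leq A\lambda.
\]
\end{proposition}

\begin{proof}
The second inequality is \eqref{eq:moriwaki}. For the first, we check that each point of $B\cap D$ outside $\Sigma$ contributes at least $2$ to $\delta^*+A\alpha$. If $m=1$, the fibre has a separating node or has total thickness at least $2$, so its contribution to $\delta^*$ suffices. If $\alpha_b\geq1/4$, then $A\alpha_b\geq2$. In the remaining case Lemma \ref{lem:age} gives $m=6$, $\alpha_b=1/6$ and a separating node, which contributes at least $1/6$ to $\delta_+$. The total is then at least $\frac16\big(\frac{4g-4}{g}+A\big)=2$.
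\end{proof}

\section{The canonical class of $Z_n$}\label{sec:canonical}

Write $\Omega=\Omega_{Y^1}(\log D)$, and let $\Omega_Z\subset\Omega$ be the saturated subsheaf of rank $d$ generically spanned by the forms pulled back from $Z$. The quotient $\Omega/\Omega_Z$ is generically the direct sum of the cotangent lines at the markings. Let $L_i\subset\Omega/\Omega_Z$ be the saturation of the $i$-th line. We may assume that all these sheaves are locally free on $Y^1$.

On a local cover $Y'$ as above, $\Omega$ pulls back to the sheaf of forms with logarithmic poles along $\tau=0$. The classifying maps from $Y'$ to $\Mbar_g$ and $\Mbar_{g,1}$ meet the boundary only over $D$, so logarithmic forms pull back to logarithmic forms. On $\Mbar_{g,1}$ there is an exact sequence
\begin{equation}\label{eq:logcot}
0\longrightarrow W\longrightarrow\Omega_{\Mbar_{g,1}}(\log)\longrightarrow\psi\longrightarrow0 .
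\end{equation}
Together with evaluation of forms at the markings, it gives regular $\mu_m$-equivariant maps
\begin{equation}\label{eq:maps}
W\longrightarrow\Omega_Z\qquad\text{and}\qquad E\longrightarrow\psi_i\longrightarrow L_i
\end{equation}
on $Y'$, and hence maps on $B'$. We shrink $Y^\circ$ so that over it $W\to\Omega_Z$ is surjective, $\bigoplus\psi_i\to\Omega/\Omega_Z$ is an isomorphism, and any $g$ markings impose independent conditions on holomorphic forms. If $Z\not\subset\rH_g$, we also remove the hyperelliptic curves.

For a test curve $B$ put $\ell=\deg\Omega_Z|_B$ and $a_i=L_i\cdot B$. Number the markings so that $a_1\leq\ldots\leq a_n$, and set
\[
a=a_g,\qquad \Phi=s+r-\ell .
\]
One should think of $\Phi$ as the anticanonical degree of $Z$.

\begin{proposition}\label{prop:canonical}
For every test curve the following hold.
\begin{enumerate}
\item[(i)] $K_Y\cdot B\geq a_1+\ldots+a_n-\Phi$.
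\item[(ii)] $a_i\geq0$, \ $\chi\leq a_1+\ldots+a_g\leq ga$, \ and \ $H\cdot B\leq2(a_1+\ldots+a_n)$.
\item[(iii)] If $Z\not\subset\rH_g$, then $\kappa\geq g\lambda-(g-2)(g-3)a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) holds because $K_Y\cdot B+s+r=\deg\Omega|_B\geq\ell+\sum a_i$.

By \eqref{eq:maps} we have $a_i\geq\psi_i\cdot B\geq0$, and $E\to L_1\oplus\ldots\oplus L_g$ is injective on $B'$. (On the interior its determinant defines Logan's divisor \cite{Lo}.) Near a point of $B'$ over $b\in B\cap D$, choose a frame of $E$ consisting of eigenvectors for $\gamma^*$. The $L_i$ are pulled back from $B$, so a frame vector with eigenvalue $e^{2\pi ij/m}$, $0\leq j<m$, maps to a multiple of $\tau^j$. The determinant thus vanishes to order at least $m\alpha_b$ in $\tau$. This gives $\lambda+\alpha\leq a_1+\ldots+a_g$, and (ii) follows.

In case (iii), the map $\Sym^2E\to W$ is generically surjective by Max Noether's theorem. Its kernel has rank $(g-2)(g-3)/2$. It has slope at most $2a$, since it embeds in $\Sym^2(L_1\oplus\ldots\oplus L_g)$. Hence $\lambda+\kappa\geq(g+1)\lambda-(g-2)(g-3)a$.
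\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose there is a constant $0\leq\nu<n-g$ such that
\begin{equation}\label{eq:goal}
\Phi\leq\chi+\nu a
\end{equation}
for every test curve. Then $Z_n$ is of general type.
\end{corollary}

\begin{proof}
Proposition \ref{prop:canonical} and the ordering of the $a_i$ give
\[
K_Y\cdot B\geq\sum_{i>g}a_i-\nu a\geq\Big(1-\frac{\nu}{n-g}\Big)\sum_{i>g}a_i\geq\frac{n-g-\nu}{2n}\,H\cdot B .
\]
Now apply Lemma \ref{lem:criterion}.
\end{proof}

Note that a bound $\Phi\leq c\chi$ with $c\geq1$ implies \eqref{eq:goal} with $\nu=g(c-1)$.

\section{Subvarieties of the hyperelliptic locus}\label{sec:hyp}

In this section $Z\subsetneq\rH_g$, so that $d\leq2g-2$, and we put $N=2g+2$. Given a test curve $B$, enlarge $B'$ to a Galois cover of $B$ over which the Weierstrass points can be numbered. We obtain a map $B'\to\overline{\rM}_{0,N}$.

For $I\subset\{1,\ldots,N\}$ with $|I|\geq 3$, let $\Omega_I$ be the pullback to $B'$ of the log cotangent bundle of $\overline{\rM}_{0,I}$. It is a subbundle of $\Omega_N:=\Omega_{\{1,\ldots,N\}}$. The Weierstrass points form an \'etale cover of $Y^1\setminus D$, so after shrinking $Y^1$ the argument for \eqref{eq:maps} gives a generically surjective map $\Omega_N\to\Omega_Z$ on $B'$. We will use the following formulas on $\overline{\rM}_{0,k}$, see \cite{ACG,KM}. Here $\delta_p$ is the sum of the boundary divisors with $p$ points on one side, for $2\leq p\leq k/2$:
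\begin{equation}\label{eq:M0k}
\sum_j\psi_j=\sum_p\frac{p(k-p)}{k-1}\,\delta_p,\qquad
K+\delta=\sum_p\Big(\frac{p(k-p)}{k-1}-1\Big)\delta_p .
\end{equation}

Recall from \cite{CH} how a node of thickness $x$ of the rational curve appears on the stable hyperelliptic curve. If it cuts off two points, it gives one non-separating node of thickness $2x$. If it cuts off an odd number of points, it gives a separating node of thickness $x/2$. Otherwise it gives two non-separating nodes of thickness $x$. So the total thickness $\delta'$ of the nodes of the rational curves over $B\setminus\Sigma$ satisfies $\delta'\leq\delta^*$.

Over a point of $\Sigma$ the rational curve has a single node. It cuts off a pair $\{i,j\}$, which the local monodromy exchanges, and the equation of the boundary divisor $\Delta_{ij}$ pulls back to $t^{1/2}$ up to a unit. Modulo $t^{1/2}$, the residue along $D$ of the image of a section of $\Omega_N$ is half of its residue along $\Delta_{ij}$. Let $u_{ij}$ be the part of the degree of $\Delta_{ij}$ which lies over $\Sigma$. Then $\sum_{i<j} u_{ij}=s/2$.

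\begin{lemma}\label{lem:hyp1}
If $d=2g-2$, then $\ell\geq\frac{2g-1}{4g+2}\,s$.
\end{lemma}

\begin{proof}
The kernel $\cN$ of $\Omega_N\to\Omega_Z$ is a line bundle. Generically it is spanned by a quadratic differential on $\mathbb{P}^1$ with simple poles. Let $I$ be the set of poles and $k=|I|\geq4$. Then $\cN\subset\Omega_I$, and for $j\in I$ the map
\[
\cN\longrightarrow\Omega_I/\Omega_{I\setminus\{j\}}=\psi_j
\]
is non-zero, where $\psi_j$ is pulled back from $\overline{\rM}_{0,I}$.

Consider a point over $\Sigma$ whose pair $\{i,j\}$ lies in $I$. Along $\Delta_{ij}$, both $\Omega_{I\setminus\{i\}}$ and $\Omega_{I\setminus\{j\}}$ equal the kernel of the residue. The residue of $\cN$ vanishes modulo $t^{1/2}$, and hence so do the maps from $\cN$ to $\psi_i$ and $\psi_j$. By \eqref{eq:M0k},
\[
k\deg\cN\leq\sum_{j\in I}\deg\psi_j-2\sum_{\{i,j\}\subset I}u_{ij}\leq\frac{k^2}{4(k-1)}\,\delta'\leq\frac k3\,\delta' .
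\]
Also by \eqref{eq:M0k}, $\deg\Omega_N\geq\frac{2g-1}{2g+1}\big(\frac s2+\delta'\big)$. Since $\ell\geq\deg\Omega_N-\deg\cN$ and $\frac{2g-1}{2g+1}>\frac13$, the lemma follows.
\end{proof}

The next estimate has a better leading coefficient, at the price of an error term.

\begin{lemma}\label{lem:hyp2}
There is a constant $C_g$, depending only on $g$, such that $\ell\geq\frac{g}{2g+2}\,s-C_g\delta^*$.
\end{lemma}

\begin{proof}
If $d=0$, then $\ell=s=0$. Otherwise put $k=d+3$, so that $4\leq k\leq N-1$. For any three indices, the differentials of the cross-ratios of the other points with these three generically form a basis of $\Omega_N$. Hence there is a set $I$ of size $k$, containing any prescribed index, such that $\Omega_I\to\Omega_Z$ is generically an isomorphism. At a point over $\Sigma$ whose pair is not contained in $I$, the residue maps the cokernel onto $\cO/(t^{1/2})$. Together with \eqref{eq:M0k} this gives
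\[
\ell\geq\deg\Omega_I+\sum_{\{i,j\}\not\subset I}u_{ij}\geq\frac s2-U,\qquad\text{where}\quad U=\frac{2}{k-1}\sum_{\{i,j\}\subset I}u_{ij}.
\]
It remains to show that $U\leq s/N+O(\delta')$ for a suitable $I$, with an implied constant depending only on $g$. Write $\approx$ for equality up to $O(\delta')$. Keel's relations give
\begin{equation}\label{eq:keel}
u_{ij}+u_{i'j'}\approx u_{i'j}+u_{ij'}
\end{equation}
for distinct indices. The numbers $u_{ij}\geq 0$ are invariant under the Galois group of $B'/B$, and vanish unless $i$ and $j$ lie in the same orbit. There are three cases.

Suppose that the action is transitive. Then $\sum_ju_{ij}$ is independent of $i$. By \eqref{eq:keel} the difference $u_{ij}-u_{i'j}$ is independent of $j$ up to $O(\delta')$, and so it is $O(\delta')$. Thus $u_{ij}\approx s/(N(N-1))$ for all pairs, and $U\approx ks/(N(N-1))\leq s/N$.

Suppose that some index $j'$ is fixed, and choose $I$ to contain it. Then $u_{ij'}=0$ for all $i$, and \eqref{eq:keel} gives $u_{ij}\approx s/((N-1)(N-2))$ for all other pairs. Hence
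\[
U\approx\frac{(k-2)s}{(N-1)(N-2)}\leq\frac sN .
\]

In the remaining case there is an invariant partition into two sets with at least two elements each. Take $i,j$ in one and $i',j'$ in the other. The right hand side of \eqref{eq:keel} vanishes, so all $u_{ij}\approx0$ and $U\approx 0$.
\end{proof}

\section{The Kodaira dimension of $Z_n$}\label{sec:kod}

We now deduce Theorem \ref{thm:main} from Theorem \ref{thm:degree}. Fix a test curve, and let $Q$ be the image of $W\to\Omega_Z$ on the cover $B'$ of Section \ref{sec:test}. It has rank $d$ and degree at most $\ell$. The Kodaira--Spencer map factors through $Q$, because $B'\to\Mbar_g$ generically factors through $Y$. As $B'\to B$ is unramified over $\Sigma$, Theorem \ref{thm:degree} gives
\begin{equation}\label{eq:ell}
\ell\geq\min\left\{\frac s2,\ \Big(\frac14-\xi\Big)s+\frac\kappa2\right\}-\frac\kappa{4g-4}.
\end{equation}
This also holds for $d=0$, when $\ell=s=\kappa=0$. Therefore $\Phi\leq\max\{\Phi_1,\Phi_2\}$, where
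\[
\Phi_1=\frac s2+r+\frac{\kappa}{4g-4},\qquad\Phi_2=\Big(\frac34+\xi\Big)s+r-\frac{2g-3}{4g-4}\,\kappa .
\]
We put
\[
e=\kappa-\frac{4g-4}{g}\,\lambda,\qquad\varepsilon_g=\frac{9(2g+1)}{16g^2}.
\]
Note that $gA\xi\leq\varepsilon_g<1$.

\begin{lemma}\label{lem:numerics}
There is a constant $c_1<4+\frac6g$, depending only on $g$, such that $\Phi_1\leq c_1\chi$. Moreover $e\geq0$ and
\begin{equation}\label{eq:Phi2}
\Phi_2\leq\Big(4+\frac{6+\varepsilon_g}{g}\Big)\lambda+\Big(4+\frac2g\Big)\alpha-\frac e2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x=s+\delta^*$. Then $\delta_0+\delta_+\geq\frac{g}{4g-4}x$, so Proposition \ref{prop:count} gives
\[
\Phi_1\leq\frac x2+\frac A2\alpha+\frac1{4g-4}\Big(12\lambda-\frac{g}{4g-4}x\Big).
\]
The right hand side increases with $x$, and $x\leq A\lambda$. We can therefore take
\[
c_1=4+\frac2g+\frac{10g-13}{4(g-1)^2}.
\]
The inequality $c_1<4+\frac6g$ is equivalent to $6g^2-19g+16>0$, which always holds.

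Next, $\delta_0+\delta_+=A\lambda-e$, so \eqref{eq:moriwaki} says that $e\geq\frac{3g-4}{g}\delta_+\geq 0$. Hence $\delta^*\leq(\delta_0+\delta_+-s)+e$. By Proposition \ref{prop:count},
\[
\Big(\frac34+\xi\Big)s+r\leq\Big(\frac34+\xi\Big)(A\lambda-e)+\frac e2+\frac A2\alpha .
\]
Subtracting $\frac{2g-3}{4g-4}\kappa\geq\frac{2g-3}{g}\lambda+\frac e4$ gives \eqref{eq:Phi2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:numerics} gives $\Phi\leq\big(4+\frac{6+\varepsilon_g}{g}\big)\chi$ for every test curve. So \eqref{eq:goal} holds with $\nu=3g+6+\varepsilon_g$, and Corollary \ref{cor:criterion} proves the theorem for $n\geq4g+7$.

Now let $n=4g+6$ and $Z\neq\rH_g$. We need \eqref{eq:goal} with a constant $\nu<3g+6$. Test curves with $\Phi\leq\Phi_1$ are covered by Lemma \ref{lem:numerics}. We may thus assume that the minimum in \eqref{eq:ell} is the second term, so that $\Phi\leq\Phi_2$.

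\smallskip
\noindent\textbf{Case 1: $Z\not\subset\rH_g$.} Here $g\geq3$. Put $v=ga-\lambda$, so that $v\geq\alpha\geq 0$ by Proposition \ref{prop:canonical}(ii). From \eqref{eq:Phi2},
\[
\Phi-\chi\leq(3g+6+\varepsilon_g)a-\frac{4v}{g}-\frac e2 .
\]
Proposition \ref{prop:canonical}(iii) can be rewritten as $(g-2)a\leq e+(g-2)^2v/g$. Hence
\[
\frac{4v}g+\frac e2\geq c\,a,\qquad\text{where}\quad c=\min\left\{\frac{g-2}2,\frac4{g-2}\right\}.
\]
For $g\geq3$ we have $\varepsilon_g\leq\frac7{16}$ and $\varepsilon_g<\frac2g$, so $c>\varepsilon_g$. We take $\nu=3g+6+\varepsilon_g-c$.

\smallskip
\noindent\textbf{Case 2: $Z\subsetneq\rH_g$.} We have $\ell\geq\frac{2g-1}{4g+2}s$. For $d=2g-2$ this is Lemma \ref{lem:hyp1}. For $d\leq2g-3$ we have $\xi=0$, and \eqref{eq:ell} and \eqref{eq:slope} give
\[
\ell\geq\frac s4+\frac{2g-3}{4g-4}\,\kappa\geq\frac{2g-1}{4g+2}\,s .
\]
Let $\eta=\frac{g}{2g+2}-\frac{2g-1}{4g+2}>0$, and average this bound with that of Lemma \ref{lem:hyp2}, giving the latter weight $w\in(0,1)$. Using Proposition \ref{prop:count} we obtain
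\[
\Phi\leq\Big(\frac{2g+3}{4g+2}-w\eta\Big)s+\Big(\frac12+wC_g\Big)(\delta^*+A\alpha).
\]
For $w$ small, depending only on $g$, both coefficients are at most some $\beta<\frac{2g+3}{4g+2}$. Then $\Phi\leq\beta A\chi$ with $\beta A<4+\frac6g$, which gives \eqref{eq:goal} with $\nu<3g+6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CHM}]
Let $Z$ be the closure of the image of $T$ in $\rM_g$. The rational map $X^n_T\dashrightarrow Z_n$ is dominant, and it is generically finite if $d=\dim T$. So the first statement follows from Theorem \ref{thm:main}.

For the second, let $T$ be the space of squarefree polynomials $h$ of degree $2g+2$, let $X$ be the family $y^2=h(x)$, and let $n=4g+6$. Consider the map $X^n_T\dashrightarrow\mathbb{A}^n$ given by the $x$-coordinates. For distinct $x_1,\ldots,x_n$, the vectors $(h(x_i))_i$ span a subspace $V\subset\mathbb{C}^n$ of dimension $2g+3$, on which any $2g+3$ coordinates are independent. The fibre is birational to $\{y\in\mathbb{C}^n\mid (y_i^2)_i\in V\}$. This is the cone over a smooth complete intersection of $2g+3$ quadrics in $\mathbb{P}^{4g+5}$, which has trivial canonical class.

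Suppose that $X^n_T$ dominates a variety of general type. Subvarieties through a very general point of the target are of general type. A rational variety does not dominate a variety of general type of positive dimension, and by \cite[Thm. 3]{Ka} neither does a variety of Kodaira dimension zero. So the map contracts the rulings of the cones, and then the complete intersections. It therefore factors through $\mathbb{A}^n$, and is constant.
\end{proof}

\section{Bogomolov's inequality on the universal curve}\label{sec:bog}

It remains to prove Theorem \ref{thm:degree}, whose notation we now adopt. Let $\Sigma\subset B$ be the set of points with simple fibre and let $F$ be the class of a fibre. Put
\[
\rho=\frac{\kappa}{4g-4},\qquad P=\frac{\omega-\rho F}{2g-2}.
\]
Then $P^2=0$, $P\cdot F=1$ and $P\cdot\omega=\rho$.

Pull \eqref{eq:logcot} back to $S$ and push it out along $W\to Q$. This gives an extension
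\begin{equation}\label{eq:E}
0\longrightarrow f^*Q\longrightarrow\cE\longrightarrow\omega\longrightarrow0 .
\end{equation}
Let $C$ be the generic fibre, a curve over $K=\mathbb{C}(B)$. On $C$ the extension class is the inclusion $Q_K^\vee\subset H^1(C,T_C)$. In particular $H^0(C,\cE_C^\vee)=0$.

\begin{lemma}\label{lem:clifford}
Let $\cH\subsetneq\cE_C$ be a subbundle of positive degree, with quotient $\cG$.
\begin{enumerate}
\item[(i)] The map $\cH\to\omega_C$ is non-zero, and $\deg\cG\geq\rk\cG$.
\item[(ii)] If all Harder--Narasimhan slopes of $\cG$ are less than $2$, then the kernel of $\cH\to\omega_C$ is $Q'\otimes\cO_C$ for a subspace $Q'\subset Q_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may extend scalars to $\overline K$. A trivial bundle has no subsheaf of positive degree, so $\cH\to\omega_C$ is non-zero. Hence the image $V$ of $Q_K\to H^0(\cG)$ generically generates $\cG$. Let $j=\rk\cG$ and choose an injection $\cO^j\to\cG$. Its dual $\cG^\vee\to\cO^j$ has cokernel of length $\deg\cG$. Since $H^0(\cG^\vee)=0$, this length is at least $j$. This proves (i).

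For (ii) it is enough to show that $\dim V=j$. Otherwise the subsheaf generated by $V$ is the direct sum of a trivial bundle and a globally generated bundle $\cG'$ of rank $j'>0$ with $H^0(\cG'^\vee)=0$. The bundle $\cG'$ is generated by $j'+1$ general sections, and dualising gives
\[
0\longrightarrow\cG'^\vee\longrightarrow\cO^{j'+1}\longrightarrow\det\cG'\longrightarrow0 .
\]
So $h^0(\det\cG')\geq j'+1$. As $\deg\cG'\leq\deg\cG<2g-2$, Clifford's theorem gives $\deg\cG'\geq2j'$. This contradicts the assumption on the slopes.
\end{proof}

\subsection{Parabolic weights at the nodes}
Choose a rational weight $0<\theta_b\leq1$ for each $b\in\Sigma$, and let $m$ be a common denominator. Let $B_1\to B$ be a cyclic cover of degree $m$ totally ramified over $\Sigma$. The surface $S_1=S\times_BB_1$ has singularities of type $A$. Let $\cS\to S_1$ be its canonical smooth Deligne--Mumford stack. We divide all degrees, lengths and intersection numbers on $B_1$ and $\cS$ by $m$, so that they are compatible with those on $B$ and $S$. We omit pullbacks from the notation.

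Let $xy=t$ be an equation for $S$ at the node over $b\in\Sigma$, and write $\theta=\theta_b$. Then $x^{1/m},y^{1/m}$ are coordinates on a chart $[\mathbb{A}^2/\mu_m]$ of $\cS$. With our normalisation the ideal $(x^\theta,y^\theta)$ has colength $\theta^2$. Let $J\subset\cO_\cS$ be the intersection of these ideals for all $b\in\Sigma$.

By the assumption on $Q$, near the fibre $F_b$ the extension \eqref{eq:E} surjects onto
\[
0\longrightarrow f^*\Omega_B(\log b)\longrightarrow\Omega_S(\log F_b)\longrightarrow\omega\longrightarrow0 .
\]
On $\cS$, consider the subsheaf of the middle term which is generated at the node by $x^{\theta}\,dx/x$ and $y^{\theta}\,dy/y$. At the other points of $F_b$ it is to be generated by $t^\theta\,dt/t$ and $dz$, where $z$ is a fibre coordinate. These descriptions agree, and do not depend on the coordinates, because $\theta\leq1$. The subsheaf meets $f^*\Omega_B(\log b)$ in the multiples of $t^\theta\,dt/t$, and its image in $\omega$ is $\omega\otimes J$.

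Let $\cE_\theta\subset\cE$ be its preimage, taken at every $b\in\Sigma$. We obtain an exact sequence
\[
0\longrightarrow f^*Q_\theta\longrightarrow\cE_\theta\longrightarrow\omega\otimes J\longrightarrow0,
\]
where $Q_\theta$ is a bundle on $B_1$ of degree $\deg Q-\sum\theta_b$. Hence
\begin{equation}\label{eq:chern}
c_1(\cE_\theta)\cdot P=\deg Q-\sum\theta_b+\rho,\qquad 2\ch_2(\cE_\theta)=\kappa-2\sum\theta_b^2 .
\end{equation}

\begin{lemma}\label{lem:bog}
Let $\cG$ be a torsion free sheaf on $\cS$, or on a root stack of $\cS$ along a smooth curve. If $\cG$ is semistable of slope $\mu>0$ on the generic fibre, then
\[
c_1(\cG)\cdot P\geq\ch_2(\cG)/\mu .
\]
\end{lemma}

\begin{proof}
The stack is smooth, with trivial generic stabiliser and projective coarse space. So it has a finite flat cover by a smooth projective surface \cite{EHKV,KV}. The pullback of $\cG$ is torsion free, and it is semistable on the generic fibre since we are in characteristic zero. Bogomolov's theorem \cite[Thm. 7.3.3]{HL} says that a torsion free sheaf of negative discriminant has a subsheaf which destabilises it with respect to every non-zero nef class. Applying this to $F$, we find
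\[
c_1(\cG)^2\geq2\rk(\cG)\ch_2(\cG).
\]
Let $k=c_1(\cG)\cdot F$. The class $c_1(\cG)-kP$ is orthogonal to $F$, so its square is at most zero by the Hodge index theorem. Thus $c_1(\cG)^2\leq2k\,c_1(\cG)\cdot P$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree} for $d\geq2g-2$]
The bundle $\cE_C$ has slope $\frac{2g-2}{d+1}<1$. It is semistable, because otherwise its last Harder--Narasimhan factor would contradict Lemma \ref{lem:clifford}(i). Take all weights equal to $\theta=\frac12-\frac3{8g}$. We have $2\theta^2\leq\frac{g-1}{2g+1}$, as this is equivalent to $6g\geq9$. So $\kappa\geq2\theta^2s$ by \eqref{eq:slope}. Lemma \ref{lem:bog} and \eqref{eq:chern} now give
\[
\deg Q-\theta s+\rho\geq\frac\kappa2-\theta^2s .
\]
Since $\theta-\theta^2=\frac14-\xi$, this proves the theorem in this case.
\end{proof}

\subsection{The Harder--Narasimhan filtration}
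From now on $d\leq2g-3$. Then $\cE_C$ has slope at least $1$, and by Lemma \ref{lem:clifford}(i) so do all its Harder--Narasimhan factors. We group together the factors of slope at least $2$, and write the resulting filtration as
\[
\cH_0\subset\cH_1\subset\ldots\subset\cH_h=\cE_C .
\]
Thus all slopes of $\cH_0$ are at least $2$, and for $i\geq1$ the quotient $\cH_i/\cH_{i-1}$ is semistable of slope $\mu_i$, with
\[
\mu_0:=2>\mu_1>\ldots>\mu_h\geq1 .
\]
We allow $\cH_0=0$, and we allow $h=0$.

If $\cH_i\neq0$, let $R_i\subset S$ be the reduced closure of the zero locus of $\cH_i\to\omega_C$. If $\cH_0=0$, put $R_0=S$. In all cases $R_i\subset R_0$. Let $s_i$ be the number of points of $\Sigma$ whose node lies on $R_i$. We choose the weights
\[
\theta_b=\begin{cases}\frac12&\text{if the node over $b$ lies on $R_0$,}\\ 1&\text{otherwise.}\end{cases}
\]
Let $\cF_i\subset\cE_\theta$ be the saturated subsheaf extending $\cH_i$, and put $u_i=2\ch_2(\cF_i)$. By \eqref{eq:chern},
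\begin{equation}\label{eq:uh}
\sum\theta_b=s-\frac{s_0}2,\qquad u_h=\kappa-2(s-s_0)-\frac{s_0}2 .
\end{equation}

Suppose that $\cH_i\neq0$. By Lemma \ref{lem:clifford}(ii) there is an exact sequence
\[
0\longrightarrow f^*Q_i\longrightarrow\cF_i\longrightarrow\omega\otimes J_i\longrightarrow0,
\]
where $Q_i\subset Q_\theta$ is a subbundle and $J_i\subset J$ is a non-zero ideal. Write $J_i=I_i(-\Gamma_i)$, with $\Gamma_i$ an effective divisor and $I_i$ of finite colength $z_i$. Then
\begin{equation}\label{eq:ui}
u_i=(\omega-\Gamma_i)^2-2z_i,\qquad(\omega-\Gamma_i)\cdot F=\deg\cH_i>0 .
\end{equation}
Let $\Gamma_i^\circ$ be obtained from $\Gamma_i$ by deleting the fibres over $\Sigma$, and define
\[
\phi_i=\kappa-\frac{(\kappa-\omega\cdot\Gamma_i^\circ)_+^2}{\kappa}.
\]
If $\cH_0=0$ we put $\phi_0=\kappa$. Finally let $\varepsilon=(s/2-\kappa)_+$.

\begin{lemma}\label{lem:nodes}
For all $0\leq i\leq h$ we have $\phi_i\geq s_i/2-\varepsilon$ and $u_h-u_i\geq-\varepsilon$.
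\end{lemma}

\begin{proof}
If $\cH_i=0$, both statements say that $\kappa\geq s/2-\varepsilon$. So let $\cH_i\neq0$.

If $\omega\cdot\Gamma_i^\circ\geq\kappa$, then $\phi_i=\kappa\geq s/2-\varepsilon$. Otherwise $\phi_i\geq\omega\cdot\Gamma_i^\circ\geq\omega\cdot R_i$. Let $R$ be a component of $R_i$, viewed on the minimal resolution of $S$. As $\omega\cdot R<\kappa$, the Hodge index theorem gives $R^2\leq(\omega\cdot R)^2/\kappa\leq\omega\cdot R$. By adjunction, the ramification divisor of the normalisation of $R$ over $B$ has degree at most
\[
\omega\cdot R+R^2\leq2\,\omega\cdot R .
\]
Every branch of $R$ through the node of a simple fibre is ramified, since there $t=xy$. Summing over the components gives $s_i\leq2\,\omega\cdot R_i\leq2\phi_i$. This proves the first inequality.

For the second, let $c_bF_b$ be the part of $\Gamma_i$ supported on the irreducible fibre over $b\in\Sigma$. We have $\deg\cH_i\geq2\theta_b$, since the weight $1$ occurs only if $\cH_0\neq0$. Therefore
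\[
(\omega-\Gamma_i)^2\leq(\omega-\Gamma_i^\circ)^2-4\sum_bc_b\theta_b .
\]
Suppose that the node over $b$ is not on $R_i$. Near it $J_i=(xy)^{c_b}I_i$ is contained in $(x^{\theta_b},y^{\theta_b})$. If $c_b<\theta_b$, this forces $I_i\subset(x^{\theta_b-c_b},y^{\theta_b-c_b})$. So in any case the node contributes at least $\theta_b^2-2c_b\theta_b$ to $z_i$. By \eqref{eq:ui},
\[
u_i\leq(\omega-\Gamma_i^\circ)^2-2\sum\nolimits'\theta_b^2,
\]
where the sum is over the nodes not on $R_i$. The other $s_i$ nodes have weight $\frac12$, and hence
\[
u_h-u_i\geq\kappa-(\omega-\Gamma_i^\circ)^2-\frac{s_i}2 .
\]
The class $\omega-\Gamma_i^\circ$ has positive degree on $F$. If its square is positive, then it has positive intersection with $\omega$. So in all cases the Hodge index theorem gives $(\omega-\Gamma_i^\circ)^2\leq\kappa-\phi_i$. Thus $u_h-u_i\geq\phi_i-s_i/2\geq-\varepsilon$.
\end{proof}

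Lemma \ref{lem:clifford}(ii) gives no control over the filtration inside $\cH_0$. Instead we make $\cH_0$ semistable by adding one more parabolic weight, along a general ample curve.

\begin{lemma}\label{lem:top}
We have $4\,c_1(\cF_0)\cdot P\geq u_0-\kappa+\phi_0$.
\end{lemma}

\begin{proof}
If $\cH_0=0$, both sides vanish. Otherwise put
\[
w=\frac{\deg\cH_0-2\rk\cH_0}{2g-2}\geq0 .
\]
Let $\omega'$ be an ample $\mathbb{Q}$-divisor on $S_1$, close to $\omega$, with $\omega'\cdot F=2g-2$. For $q$ large and divisible, let $\Lambda\in|q\omega'|$ be a general curve. It is smooth and irreducible, and it avoids the singular points of $S_1$ and the cosupport of $I_0$. Pass to a root stack along $\Lambda$ on which $\frac wq\Lambda$ is Cartier, and let $\cF'\subset\cF_0$ be the preimage of $\omega\otimes J_0(-\frac wq\Lambda)$. On the generic fibre $\cF'$ has slope $2$.

We claim that it is semistable there. By uniqueness of the maximal destabilising subbundle, it suffices to test subbundles defined over $\mathbb{C}(B_1)$. These have the form $\cH\cap\cF'$, for subbundles $\cH\subset\cH_0$ over that field. The curve $\Lambda$ is a single closed point of the generic fibre, of degree greater than $2g-2$. If $\cH\to\omega_C$ vanishes at this point, then $\deg\cH\leq0$, because the kernel lies in a trivial bundle. If it does not vanish there, then $\cF'/(\cH\cap\cF')$ is the pullback of $\cH_0/\cH$, which has slope at least $2$. This proves the claim.

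Apply Lemma \ref{lem:bog} to $\cF'$ and let $\omega'$ tend to $\omega$. We obtain
\[
4\big(c_1(\cF_0)\cdot P-w\rho\big)\geq u_0-2w\,\omega\cdot(\omega-\Gamma_0)+w^2\kappa .
\]
Now $\omega\cdot(\omega-\Gamma_0)\leq(\kappa-\omega\cdot\Gamma_0^\circ)_+$. Completing the square in $w$ shows that the right hand side is at least $u_0-\kappa+\phi_0$. As $w\rho\geq0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree} for $d\leq2g-3$]
Apply Lemma \ref{lem:top} to $\cF_0$, and Lemma \ref{lem:bog} to each $\cF_i/\cF_{i-1}$. Summation by parts gives
\begin{align*}
2\,c_1(\cE_\theta)\cdot P&\geq\frac{u_0-\kappa+\phi_0}2+\sum_{i=1}^h\frac{u_i-u_{i-1}}{\mu_i}\\
&=\frac{u_h-\kappa+\phi_0}{2}+\sum_{i=1}^h\Big(\frac1{\mu_i}-\frac1{\mu_{i-1}}\Big)(u_h-u_{i-1}).
\end{align*}
By \eqref{eq:uh} and Lemma \ref{lem:nodes}, the first term is at least $-(s-s_0)-\varepsilon/2$. The coefficients in the sum are positive and add up to $\frac1{\mu_h}-\frac12\leq\frac12$, so the sum is at least $-\varepsilon/2$. Using \eqref{eq:chern} and \eqref{eq:uh} we get
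\[
2\Big(\deg Q-s+\frac{s_0}2+\rho\Big)\geq-(s-s_0)-\varepsilon .
\]
The terms in $s_0$ cancel, and we conclude that
\[
\deg Q\geq\frac{s-\varepsilon}2-\rho=\min\left\{\frac s2,\ \frac s4+\frac\kappa2\right\}-\frac{\kappa}{4g-4}.\qedhere
\]
\end{proof}

\end{document}
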